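\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\mathsf e}
\newcommand{\g}{\mathsf g}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\par\medskip\noindent{\sc #1}}

\begin{document}
\title{A Stone--von Neumann theorem\\ for Poisson manifolds}
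\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the quantizations of an arbitrary Poisson manifold up to infinite multiplicity, unitary conjugation and an error of order $\hbar$. The complete invariant is a sequence of subsets, read off from the small eigenvalues of a Clifford operator. The sequences which occur are exactly those that are almost unions of symplectic leaves. We also determine when one quantization is, up to the same error, a direct summand of boundedly many copies of another. The Poisson structure need not be regular, linearizable or integrable.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

This article addresses two questions. When is one approximate solution of a system of commutation relations contained in another? And how many quantizations does a classical phase space have? We answer both for all Poisson manifolds with precision $O(\hbar)$, the first up to bounded multiplicity and the second up to infinite multiplicity.

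\begin{rem}
Our starting point is the work of Ioos, Kazhdan and Polterovich \cite{IKP}. They deduced from the stability of almost representations of $\mathfrak{su}(2)$ and of the quantum torus that, under a dimension bound, quantizations of $S^2$ or $\mathbb T^2$ on the same Hilbert spaces are conjugate up to $O(\hbar)$. Charles \cite{Ch} had compared the Berezin--Toeplitz quantizations attached to different complex structures. In infinite multiplicity, bounded perturbations of constant commutation relations were constructed by Haagerup and R\o rdam \cite{HR}, see also \cite{Gao,GS}. For general Poisson manifolds, formal quantizations were classified by Kontsevich \cite{Ko}, and operator quantizations with remainder $o(\hbar)$ in the Dirac condition were constructed by Li \cite{Li}. We know of no published classification of operator quantizations in this generality.
\end{rem}

\subsection{Almost representations and quantization}

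Let $(P,\pi)$ be a Poisson manifold with an auxiliary Riemannian metric, and put $\hbar=1/k$. All Hilbert spaces are separable.

\begin{defin}\label{def}
A \emph{quantization} of $P$ is a sequence of unital, $*$-preserving linear maps $T=T_k:C^\infty(P,\C)\to B(H_k)$, with $H_k\ne0$, such that
\begin{itemize}
\item[(Q1)] $\|T(f)\|\le C|f|$;
\item[(Q2)] $\|T(f)T(g)-T(fg)\|\le C\hbar\,|f|\,|g|$;
\item[(Q3)] $\|[T(f),T(g)]-i\hbar\,T(\{f,g\})\|\le C\hbar^2|f|\,|g|$.
\end{itemize}
Here $|\cdot|$ is a $C^s$-norm over a compact subset of $P$, and neither this norm nor $C$ depends on $k$. Two quantizations $T,Q$ are \emph{semi-classically equivalent} if there are unitaries $U_k$, for large $k$, with $U_k^{-1}Q_k(f)U_k=T_k(f)+O(\hbar)$ for all $f$. They are \emph{stably equivalent} if the countable direct sums $T^{\oplus\infty}$ and $Q^{\oplus\infty}$ are semi-classically equivalent.
\end{defin}

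The geometric quantizations of \cite{IKP} satisfy these axioms. We impose no condition on $\dim H_k$ and no lower bound on $\|T(f)\|$.

\begin{exam}\label{ex}
Let $P=\R^d$. Call a bounded sequence of self-adjoint $d$-tuples $X$ an \emph{almost representation} of $\pi$ if
\[
[X_i,X_j]=i\hbar\,\pi_{ij}(X)+O(\hbar^2).
\]
Here $f(X)=\int\hat f(\eta)e^{i\eta\cdot X}d\eta$ is the Weyl calculus, which has compact support by the Paley--Wiener theorem. Then $f\mapsto f(X)$ is a quantization, by Duhamel's formula as in the proof of Proposition \ref{cell}. For linear $\pi$, the condition says that the operators $-iX_j/\hbar$ satisfy the relations of a Lie algebra up to a bounded error. For $\pi=0$, it says that they commute up to a bounded error.
\end{exam}

\subsection{Comparison of quantizations}

Fix a proper embedding $(x_1,\dots,x_N):P\to\R^N$, and anticommuting self-adjoint involutions $\gamma_1,\dots,\gamma_N$ of a finite-dimensional space $\mathbb S$. For $\xi\in P$, set
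\begin{equation}\label{loc}
D_\xi=\sum_j\big(T(x_j)-x_j(\xi)\big)\otimes\gamma_j,\qquad
n_T(\xi,r)=\operatorname{rank}1_{[-r\hbar,r\hbar]}(D_\xi).
\end{equation}
The operator $D_\xi$ is known as the spectral localizer \cite{Ki,Lo}, and physicists use it to probe matrix geometries \cite{BD,SS}. We think of $n_T(\xi,r)\in\N\cup\{\infty\}$ as the number of quantum states located at $\xi$. Our first main result is the following.

\begin{thm}\label{main1}
For two quantizations $T,Q$ of a Poisson manifold, acting on $H_k$ and $H_k^Q$, the following are equivalent.
\begin{itemize}
\item[(a)] There are $m\in\N$ and, for large $k$, isometries $V_k:H_k\to H_k^Q\otimes\C^m$ such that
\[
(Q_k(f)\otimes1)V_k-V_kT_k(f)=O(\hbar)\quad\text{for all }f\in C^\infty(P).
\]
\item[(b)] For every $r$ there are $r'$ and $m\in\N$ such that, for large $k$,
\[
n_T(\xi,r)\le m\,n_Q(\xi,r')\quad\text{for all }\xi\in P.
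\]
\end{itemize}
The same holds with $m=\infty$ in both statements, where $\C^\infty=\ell^2$ and $\infty\cdot0=0$.
\end{thm}

\subsection{Classification and applications}

A \emph{cotangent path} is a path $c:[0,1]\to P$ with $\dot c=\pi^\sharp\alpha$, for a piecewise continuous covector field $\alpha$ along $c$. Such paths sweep out the symplectic leaves. A sequence $S=(S_k)$ of subsets of $P$ is \emph{almost invariant} if every cotangent path starting in $S_k$ ends within $O(\hbar)$ of $S_k$. The constant may depend on a bound for $|\alpha|$ and on a compact set containing the path. Two sequences of subsets are \emph{close} if their Hausdorff distance is $O(\hbar)$. We disregard finitely many $k$ throughout.

\begin{thm}\label{main2}
Let $P$ be a Poisson manifold.
\begin{enumerate}
\item For a quantization $T$ and all large $r$, the sequences $\{\xi:n_T(\xi,r)>0\}$ are close to each other. They consist of non-empty subsets of a fixed compact set, and they are almost invariant. We call their class the \emph{support} of $T$.
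\item Two quantizations are stably equivalent if and only if their supports are close.
\item Every almost invariant sequence of non-empty subsets of a compact set is the support of a quantization.
\end{enumerate}
\end{thm}

Thus the support is a bijection from stable equivalence classes of quantizations onto closeness classes of such sequences. In the setting of Example \ref{ex} this has a consequence of Ulam type: if some genuine solution of the relations has the same support as $X$, then $X^{\oplus\infty}$ is within $O(\hbar)$ of a genuine solution.

\begin{cor}\label{unique}
Each of the following has exactly one quantization up to stable equivalence:
\begin{enumerate}
\item a closed connected symplectic manifold;
\item a closed $3$-manifold $\Gamma\backslash PSL_2(\R)$ with $\pi=E_1\wedge E_2$, where $E_1,E_2$ are left-invariant fields spanning the upper triangular subalgebra.
\end{enumerate}
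\end{cor}

The first case is the stable form of \cite[Conjecture 1.10]{IKP}, with no assumption on dimensions. The second shows that uniqueness of quantization is not confined to symplectic manifolds.

\begin{rem}
The precision $O(\hbar)$ cannot be improved, since the axioms are preserved by $T(f)\mapsto T(f+\hbar Yf)$ for any vector field $Y$. Nor can stabilization be dropped in Theorem \ref{main2}. For $S^2$ with $\pi=0$, compare the normalized spin matrices of size $k^2$ with the diagonal matrices given by an $O(\hbar)$-dense set of $k^2$ points. Both have support $S^2$. The operators $\sum T(x_j)\otimes\gamma_j$ are uniformly invertible and have different signatures, so the two are not semi-classically equivalent. We do not classify quantizations without stabilization.
\end{rem}

The main difficulty is that the eigenvalues of $\pi(\xi)$ may have any sizes between $\hbar$ and $1$, and no normal form covers all these scales. We borrow the induction which Fefferman and Phong \cite{FP} devised for non-negative symbols. We cut $P$ into cells of size $|\pi(\xi)|$. After rescaling, each cell carries a quantization with Planck constant $\hbar/|\pi(\xi)|$. A quantum version of Weinstein's splitting theorem \cite{We} removes two dimensions from it. Section \ref{s2} sets up the local language, and Sections \ref{s3} and \ref{s4} treat splitting and rescaling. The two theorems are proved in Sections \ref{s5} and \ref{s6}.

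\section{Local quantizations and quasimodes}\label{s2}

From now on, all objects depend on a suppressed index in an arbitrary set, and $\hbar\in(0,1]$ is a function of this index. The manifold is fixed, while $\pi$ may vary in a bounded subset of $C^\infty$. Estimates are uniform in the index, in points ranging over compact sets, and in functions ranging over bounded subsets of $\cD=\cD(P)=C_c^\infty(P,\C)$. Equivalently, on each compact set they involve finitely many derivatives. Points and cells may be absorbed into the index. We freely discard the indices with $\hbar$ above a given constant.

Write $\cD^+$ for $\cD$ with a unit adjoined, viewed as functions on $P\cup\{\infty\}$. Cutoff functions are real, and $\chi\prec\chi'$ means that $\chi'=1$ near $\supp\chi$.

A \emph{local quantization} is a $*$-preserving linear map $T:\cD\to B(H)$ with $T(f)=O(1)$ and
\[
T(f)T(g)=T(fg)+O(\hbar),\qquad[T(f),T(g)]=i\hbar T(\{f,g\})+O(\hbar^2).
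\]
We extend it to $\cD^+$ by $T(1)=1$. Local quantizations can be restricted to open sets. They can also be tensored, by expanding test functions in series of products. If a projection $\Pi$ commutes with $A,A'$ up to $O(\hbar)$, then
\begin{equation}\label{compress}
[\Pi A\Pi,\Pi A'\Pi]=\Pi[A,A']\Pi+O(\hbar^2).
\end{equation}

\begin{lemma}\label{calc}
Let $A,A'$ be self-adjoint, not necessarily bounded uniformly in the index.
\begin{enumerate}
\item Let $R$ be a continuous linear map from test functions to operators, and let $s$ be a real function, bounded in $C^\infty$. If $AR(g)=R(sg)+O(\hbar)$, then $e^{itA}R(g)=R(e^{its}g)+O(\hbar(1+|t|)^C)$. Hence $\varphi(A)R(g)=R(\varphi(s)g)+O(\hbar)$ for $\varphi\in C_c^\infty(\R)$.
\item If $AV-VA'=O(\hbar)$ and $\varphi'\in C_c^\infty(\R)$, then $\varphi(A)V-V\varphi(A')=O(\hbar)$.
\item Let $\phi$ be the time-one map of a time-dependent Hamiltonian bounded in $\cD$. Then there is a unitary $W$ with $WT(g)W^*=T(g\circ\phi)+O(\hbar)$.
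\end{enumerate}
\end{lemma}

\begin{proof}
For 1, differentiate $e^{i(t-\tau)A}R(e^{i\tau s}g)$ in $\tau$, and then use the Fourier transform. The proof of 2 is the same. Statement 3 is Egorov's theorem: conjugate the quantization of the transported function by the Schr\"odinger flow, and note that the derivative is $O(\hbar)$.
\end{proof}

A \emph{probe} at $\xi$ is $F=\sum f_j\gamma_j$, where the $f_j\in\cD^+$ are real and bounded, vanish at $\xi$, and satisfy $|f|\ge c\min(1,\dist(\cdot,\xi))$ on $P\cup\{\infty\}$. Its \emph{metric} is $\g=\sum df_j(\xi)^2$. A \emph{quasimode} at $\xi$ is a vector $v\in H\otimes\mathbb S$ with $\|T(F)v\|=O(\hbar)\|v\|$. Let $n(r)$ be the rank of $1_{[-r\hbar,r\hbar]}(T(F))$. This is the largest dimension of a subspace on which $\|T(F)v\|\le r\hbar\|v\|$.

For two such counting functions, write $n\preceq n'$ if for every $r$ there are $r'$ and $m\in\N$ with
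\[
n(r)\le m\,n'(r')\quad\text{whenever }\hbar\le1/r'.
\]
If two Planck constants are involved, the larger one is meant. Write $n\asymp n'$ if this holds in both directions, and $\preceq_\infty$, $\asymp_\infty$ for the versions with $m=\infty$.

\begin{lemma}\label{quasi}
If $v$ is a unit quasimode at $\xi$ and $g\in\cD^+$ vanishes to second order at $\xi$, then $T(g)v=O(\hbar)$. Up to $\asymp$, the counting function depends only on $\xi$ and $\g$.
\end{lemma}

\begin{proof}
Put $D=T(F)$. Since $D^2=\sum T(f_j)^2+O(\hbar)$, we have $\|T(f_j)w\|\le\|Dw\|+C\sqrt\hbar\,\|w\|$. Apply this to $w=v$, and then to $w=T(f_l)v$, for which $Dw=O(\hbar)$. We get $T(f_j)T(f_l)v=O(\hbar)$. Near $\xi$ some of the $f_j$ form a coordinate system, so $g=\sum c_{jl}f_jf_l$ with bounded $c_{jl}\in\cD^+$. This proves the first claim.

Two probes with the same metric have the same differentials at $\xi$ after adding zero components and applying an orthogonal transformation. These operations change the counting function at most by a constant factor. The first claim then shows that the two probes have the same quasimodes.
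\end{proof}

We denote the class of the counting function by $n_T(\xi,\g)$. Let $F_1$ be the linear part of $F$ in a chart, and let $\chi=1$ near $\xi$. Applying the lemma to $F$ and to the probe $\chi F_1+(1-\chi)\gamma_0$, we see that a unit vector $v$ is a quasimode if and only if
\begin{equation}\label{crit}
T(\chi)v=v+O(\hbar)\quad\text{and}\quad T(\chi F_1)v=O(\hbar).
\end{equation}

For a quantization in the sense of Definition \ref{def}, the operator \eqref{loc} comes from the probe with components $\chi(x_j-x_j(\xi))$ and $1-\chi$, for a sufficiently wide cutoff $\chi$. For $\xi$ outside a compact set, $D_\xi$ is uniformly invertible by (Q1) and (Q2).

\section{Splitting off an oscillator}\label{s3}

Give $\C$ the coordinate $z=(q+ip)/\sqrt2$, with $\{q,p\}=1$. Let $T_0$ be its Weyl quantization on $\mathcal F=L^2(\R)$. Write $b$ for the annihilation operator and $\Omega$ for the vacuum, so that $b\Omega=0$ and $b^*b\ge\hbar$ on $\Omega^\perp$.

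We use Weinstein's theorem \cite{We} in the following form. Suppose that $\pi$ is bounded in $C^\infty$ near $\xi$ and $|\pi(\xi)|\ge c>0$. Then a neighbourhood of $\xi$ is Poisson isomorphic to a product $2\D\times U_1$, with $\xi$ at the origin. Here $\D\subset\C$ is a disc, and $U_1\subset\R^{d-2}$ is a ball with some Poisson structure. The proof uses only flows and the inverse function theorem. Hence $\D$ and $U_1$ can be fixed, and the isomorphism, its inverse and the Poisson structure of $U_1$ are bounded in $C^\infty$.

\begin{prop}\label{split}
Let $T$ be a local quantization of $2\D\times U_1$, and let $U'\Subset U_1$ be open. There are a local quantization $T'$ of $U'$ on a space $H'$ and a contraction $\Phi:H\to\mathcal F\otimes H'$ with the following property. For $T''=T_0\otimes T'$ and $f\in\cD(\D\times U')$, we have, up to $O(\hbar)$,
\[
\Phi T(f)=T''(f)\Phi,\qquad\Phi^*\Phi T(f)=T(f),\qquad\Phi\Phi^*T''(f)=T''(f).
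\]
\end{prop}

\begin{proof}
We find the vacuum space with a ladder operator, in the spirit of \cite{IKP}. We then exchange the approximate oscillator with an exact one.

\step{Step 1:} Take a cutoff $\kappa$ equal to $1$ on $\D\times U'$, and set
\[
a=T(\kappa z),\qquad A=a^*a/\hbar,\qquad A'=aa^*/\hbar,\qquad\Pi=1_{[0,1/2]}(A).
\]
Let $G=T(\theta(z)g(y))$, with $\theta\in\cD(\D)$ radial and $g\in\cD(U')$. Since $\{|z|^2,\theta g\}=0$, we have $[A,G]=O(\hbar)$. Since $i\{z,\bar z\}=1$, we have $A'G=G(A+1)+O(\hbar)$. For $\varphi\in C_c^\infty(-1,1)$, Lemma \ref{calc} now gives $\varphi(A')G=O(\hbar)$. Therefore
\begin{equation}\label{ladder}
a\varphi(A)G=\varphi(A')aG=O(\hbar).
\end{equation}
If $\supp\varphi\subset[1/4,3/4]$, this implies $\varphi(A)G=O(\sqrt\hbar)$. Choose $G_1$ of the same form as $G$, with $G_1G=G+O(\hbar)$. Then
\[
\varphi(A)^2G=\varphi(A)G_1\,\varphi(A)G+O(\hbar)=O(\hbar).
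\]
Hence $1_{[1/3,2/3]}(A)G=O(\hbar)$. It follows that $\Pi G=\varphi_0(A)G+O(\hbar)$, for a smooth $\varphi_0$ equal to $1$ on $[0,1/3]$ and supported in $(-1,2/3)$. With \eqref{ladder}, this yields
\begin{equation}\label{vac}
[\Pi,G]=O(\hbar),\qquad T(zf)\Pi=O(\hbar)\quad\text{for }f\in\cD(\D\times U').
\end{equation}
Fix $\theta$ equal to $1$ near $0$, and define $T'(g)=\Pi T(\theta g)\Pi$ on $H'=\Pi H$. As $\theta^2-\theta$ is divisible by $z$, formulas \eqref{compress} and \eqref{vac} show that $T'$ is a local quantization.

\step{Step 2:} Consider $\hat T=T_0\otimes T$, with variables $(\zeta,z,y)$. The rotation $(\zeta,z)\mapsto(-z,\zeta)$ is generated by a quadratic Hamiltonian. Cut it off outside an invariant neighbourhood of $\D\times\D\times U'$. Lemma \ref{calc} gives a unitary $W$ such that, for $\vartheta\in\cD(\D)$,
\[
W\,\hat T\big(\vartheta(\zeta)f(z,y)\big)=\hat T\big(\vartheta(-z)f(\zeta,y)\big)W+O(\hbar).
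\]
Put $\iota v=\Omega\otimes v$ and $\Phi=(1\otimes\Pi)W\iota$. Take $\vartheta=\theta$. Since $T_0(\theta)\Omega=\Omega+O(\hbar)$, formula \eqref{vac} gives the first identity.

Next take $\vartheta=\zeta\theta$. As $T_0(\zeta\theta)\Omega=O(\hbar)$, we get $aW\iota T(f)=O(\hbar)$, and so $(1-\Pi)W\iota T(f)=O(\sqrt\hbar)$. Consequently $T(f_1)(1-\Phi^*\Phi)T(f)=O(\hbar)$ for $f\prec f_1$. Since $\Phi^*\Phi$ commutes with $T(f_1)$ up to $O(\hbar)$, the second identity follows.

Finally, $W^*T''(f)=\hat T(\theta(\zeta)f(z,y))W^*\Pi+O(\hbar)$. By \eqref{vac} and the case $\vartheta=\zeta\theta$, the operator $b$ annihilates the main term up to $O(\hbar)$. Thus $(1-\iota\iota^*)W^*T''(f)=O(\sqrt\hbar)$, and the third identity follows in the same way.
\end{proof}

\begin{lemma}\label{splitcount}
For $\xi=(z,y)\in\D\times U'$ and any metric $\g$, there is a metric $\g'$ with
\[
n_T(\xi,\g)\asymp n_{T''}(\xi,\g)\asymp n_{T'}(y,\g').
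\]
The second relation holds for any local quantization $T'$.
\end{lemma}

\begin{proof}
By \eqref{crit}, the operators $\Phi$ and $\Phi^*$ carry quasimodes to quasimodes almost isometrically. This gives the first relation.

For the second, we first reduce to a product metric. Choose $\g$-orthonormal covectors $\alpha,\beta$ spanning an eigenplane of $\pi(\xi)$ with the largest eigenvalue $\mu=\pi(\alpha,\beta)$. Then $\mu$ is bounded above and below, and the $\g$-orthogonal and $\pi$-orthogonal complements of this plane coincide.

A transvection $\sigma\mapsto\sigma+t\pi(\sigma,\tau)\tau$ of $T^*_\xi$ is induced by the flow of a quadratic Hamiltonian centred at $\xi$. If $|\pi(\sigma,\sigma')|\ge c$, then a bounded transvection with $\tau=\sigma'-\sigma$ sends $\sigma$ to $\sigma'$. Two such moves send $\alpha/\sqrt\mu$ to $dq$, through a unit covector whose pairings with both are bounded below. Two more send the image of $\beta/\sqrt\mu$ to $dp$, through one of $dp\pm dq$, and these fix $dq$. The complement of the plane is then sent to the span of the $dy_j$. By Lemma \ref{calc}, we may therefore assume $\g=\mu(dq^2+dp^2)+\g'$.

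Take probes $F^0,F'$ on the two factors, with mutually anticommuting Clifford generators. Put $D^0=T_0(F^0)\otimes1$ and $D'=1\otimes T'(F')$. By \eqref{crit}, the quasimodes of $T''$ are the vectors on which $D^0+D'$ is $O(\hbar)$. Since $(D^0+D')^2=(D^0)^2+(D')^2$, we get $n_{T''}\asymp n_{T_0}n_{T'}$. The linear part of $F^0$ is quantized by a multiple of
\[
\begin{pmatrix}0&b^*-\bar z\\ b-z&0\end{pmatrix}.
\]
The kernel of this operator is spanned by a coherent state, and its other eigenvalues have modulus at least $\sqrt\hbar$. Hence $n_{T_0}\asymp1$.
\end{proof}

\section{Rescaling}\label{s4}

\subsection{General setting}

Let $T$ be a local quantization of an open set $U\subset\R^d$, and let $K\subset U$ be compact. Fix a small $\delta_*\le1/16$ and cutoffs $\kappa_0\prec\kappa$, with $\kappa_0=1$ on the $2\delta_*$-neighbourhood of $K$. Replacing $(\pi,\hbar)$ by $(\pi/C,C\hbar)$, we assume that $|\pi|\le\delta_*/10$ on $K$.

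Let $p=(p_a)$ be the list consisting of $1-\kappa_0$ and the functions $\kappa\pi_{ij}$, $i<j$. Then $|p|=|\pi|$ near $K$, and $|p|\ge1$ outside $\supp\kappa_0$. Set
\[
X_j=T(\kappa x_j),\qquad\lambda=\Big(\hbar^2+\sum_aT(p_a)^2\Big)^{1/2}.
\]
Every bracket $\{f,g\}$ is a combination of the $p_a$ with coefficients bounded in $\cD$. This gives the first two of the estimates
\begin{equation}\label{weight}
T(\{f,g\})=O(1)\lambda,\quad[T(f),T(g)]=O(\hbar)\lambda,\quad[T(f),\log\lambda]=O(\hbar).
\end{equation}
For the third, note that $[T(f),\lambda^2]=\lambda Z\lambda$ with $Z=O(\hbar)$. Then
\[
[T(f),\log\lambda^2]=\int_0^\infty\frac\lambda{\lambda^2+t}\,Z\,\frac\lambda{\lambda^2+t}\,dt
\]
is the image of $Z$ under a unital completely positive map. Also, Lemma \ref{calc} with $A=\lambda^2$ gives
\begin{equation}\label{outside}
T(c)\,1_{[0,1/2]}(\lambda)=O(\hbar)\quad\text{if }c\in\cD^+\text{ vanishes on }\supp\kappa_0.
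\end{equation}

For a scale $\delta\in[\hbar,\delta_*]$, put
\[
h=\hbar/\delta,\qquad\Lambda=\lambda/\delta,\qquad\e=1_{[0,8]}(\Lambda),\qquad E(\eta)=\exp(i\eta\cdot X/\delta).
\]
All estimates below are uniform in $\delta$. From $[X_j,\lambda^2]=\lambda O(\hbar)\lambda$ and Gronwall's lemma, we have $\|\Lambda E(\eta)v\|\le e^{Ch|\eta|}\|\Lambda v\|$. Duhamel's formula and \eqref{weight} then give, for $|\eta|,|\eta'|=O(1/h)$,
\begin{equation}\label{duh}
\begin{split}
[T(f),E(\eta)]&=O(\hbar|\eta|)\Lambda,\\
\partial_jE(\eta)&=i\delta^{-1}X_jE(\eta)+O(h|\eta|)\Lambda,\\
E(\eta)E(\eta')&=E(\eta+\eta')+O(h|\eta||\eta'|)\Lambda.
\end{split}
\end{equation}
Fix an even cutoff $\rho$ equal to $1$ near $0$. For $\xi\in\R^d$ and $g(u)=\int\hat g(\eta)e^{i\eta\cdot u}d\eta$ in $\cD(\R^d)$, define
\[
\Op_\xi(g)=\int\hat g(\eta)\rho(h\eta)e^{-i\eta\cdot\xi/\delta}E(\eta)\,d\eta,\qquad R_\xi(g)=\Op_\xi(g)\,\e.
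\]
The factor $\rho$ keeps us in the range of \eqref{duh}. It changes $\hat g$ by $O(h^\infty)$ in the Schwartz space. Write $p^\xi(u)=p(\xi+\delta u)/\delta$ and $\Lambda_\xi=(h^2+|p^\xi|^2)^{1/2}$. The letter $\psi$ always denotes a smooth function on $[0,\infty)$ which has compact support and is constant near $0$.

\begin{lemma}
Uniformly in $\xi\in\R^d$, and for $f\in\cD^+(U)$,
\begin{align}
(X_j-\xi_j)R_\xi(g)&=\delta R_\xi(u_jg)+O(\hbar),\label{r1}\\
T(f)R_\xi(g)&=R_\xi\big(f(\xi+\delta\,\cdot)g\big)+O(\hbar),\label{r2}\\
\psi(\Lambda)R_\xi(g)&=R_\xi\big(\psi(\Lambda_\xi)g\big)+O(h).\label{r3}
\end{align}
\end{lemma}

\begin{proof}
Formula \eqref{r1} follows from the second line of \eqref{duh} by integration by parts.

For $f\in\cD(U)$, put $f(X)=\int\hat f(\eta)e^{i\eta\cdot X}d\eta$. By \eqref{r1} and Lemma \ref{calc}, formula \eqref{r2} holds with $f(X)$ in place of $T(f)$. The same lemma gives
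\begin{equation}\label{weyl}
f(X)=T(f)+T(c)+O(\hbar),\qquad c=f\circ(\kappa x)-f,
\end{equation}
and $c$ vanishes on $\supp\kappa_0$. By \eqref{outside} and the first line of \eqref{duh}, we have $T(c)R_\xi(g)=O(\hbar)$. This proves \eqref{r2}.

Let $A_a=T(p_a)/\delta$ and $s=(1+\Lambda_\xi^2)^{-1}$. The derivatives of $p^\xi$ are bounded, so $s$ and $sp_a^\xi$ are bounded in $C^\infty$. Applying \eqref{r2} twice, we get
\[
(1+\Lambda^2)R_\xi(sg)=R_\xi(g)+O(h)+\sum_aA_a\,O(h).
\]
As $\|(1+\Lambda^2)^{-1}A_a\|\le1$, this gives $(1+\Lambda^2)^{-1}R_\xi(g)=R_\xi(sg)+O(h)$. Now \eqref{r3} follows from Lemma \ref{calc}.
\end{proof}

\subsection{The quantization of a cell}

Fix a ball $B\subset\R^d$ about $0$, of radius at most $1$, so small that $|p^\xi(u)-p^\xi(0)|\le1/10$ on $B$. A \emph{cell} is a pair $\nu=(\xi,\delta)$ with $\xi\in K$ and $|\pi(\xi)|\le4\delta$. It is \emph{regular} if moreover $|\pi(\xi)|\ge\delta/4$. The Poisson structures $\pi^\nu(u)=\pi(\xi+\delta u)/\delta$ on $B$ are bounded in $C^\infty$. For regular cells, Weinstein's theorem applies to them uniformly at $u=0$. We write $\Op_\nu,R_\nu$ for $\Op_\xi,R_\xi$ at scale $\delta$.

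\begin{prop}\label{cell}
The maps $T_\nu(g)=\e\Op_\nu(g)\e$, indexed by all cells, form a local quantization of $(B,\pi^\nu)$ with Planck constant $h$, and $R_\nu(g)=T_\nu(g)+O(h)$. If $\xi'=\xi+\delta u'$ with $u'$ in a compact subset of $B$, then
\[
n_T(\xi',\g)\asymp n_{T_\nu}(u',\g).
\]
Moreover, every unit quasimode $v$ of $T$ at $\xi'$ satisfies
\begin{equation}\label{conc}
(X_j-\xi'_j)v=O(\delta\sqrt h),\qquad T_\nu(g)v=g(u')v+O(\sqrt h).
\end{equation}
\end{prop}

\begin{proof}
\step{Step 1:} We have $\Lambda_\xi<6$ on $B$, so \eqref{r3} gives $(1-\e)R_\nu(g)=O(h)$. Thus $\e$ commutes with $\Op_\nu(g)$ up to $O(h)$. Multiplicativity now follows from the last line of \eqref{duh}.

For commutators, use
\[
[e^A,e^{A'}]=\int_0^1\!\!\int_0^1e^{sA}e^{tA'}[A,A']\,e^{(1-t)A'}e^{(1-s)A}\,ds\,dt .
\]
We have $[X_i/\delta,X_j/\delta]=ihM_{ij}+O(h^2)$, where $M_{ij}=T(\{\kappa x_i,\kappa x_j\})/\delta$, and $\e M_{ij}=O(1)$ by \eqref{weight}. Using \eqref{duh}, move $M_{ij}$ to the left and merge the exponentials. This gives
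\[
\e[E(\eta),E(\eta')]\e=-ih\sum\eta_i\eta'_j\,\e M_{ij}E(\eta+\eta')\e+O(h^2),
\]
with constants polynomial in $\eta,\eta'$. After integration,
\[
\e[\Op_\nu(g),\Op_\nu(g')]\e=ih\sum\e M_{ij}R_\nu(\partial_ig\,\partial_jg')+O(h^2).
\]
By \eqref{r2} and \eqref{compress}, this is the commutator axiom for $T_\nu$.

\step{Step 2:} Let $v$ be a unit quasimode at $\xi'$, and put $\sigma^2=\sum\|(X_j-\xi'_j)v\|^2$. Let $D_1=F_1(X-\xi')$, where $F_1$ is the linear part of the probe. Lemma \ref{quasi} gives $D_1v=O(\hbar)$ and
\[
(T(p_a)-p_a(\xi'))v=O(\sigma+\hbar).
\]
In particular $\|\lambda v\|=O(\delta+\sigma)$. Expanding $D_1^2$ and using \eqref{weight}, we get $\sigma^2=O(\hbar^2+\hbar\delta+\hbar\sigma)$. Hence $\sigma=O(\delta\sqrt h)$, and so $\Op_\nu(g)v=g(u')v+O(\sqrt h)$.

We also obtain $A_av=p^\xi_a(u')v+O(\sqrt h)$. As in the proof of \eqref{r3}, it follows that $v$ is an eigenvector of $(1+\Lambda^2)^{-1}$ up to $O(\sqrt h)$, with eigenvalue at least $1/37$. On the range of $1-\e$ this operator is at most $1/65$. Therefore $\e v=v+O(\sqrt h)$, which proves \eqref{conc}.

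\step{Step 3:} Take $\chi\prec\chi'$ in $\cD(B)$ with $\chi=1$ near $u'$, and put $w=R_\nu(\chi)^*v=v+O(\sqrt h)$. Then $T_\nu(\chi')w=w+O(h)$. By the adjoint of \eqref{r1},
\[
T_\nu\big(\chi'F_1(\cdot-u')\big)w=\delta^{-1}R_\nu(\chi)^*D_1v+O(h)=O(h).
\]
So $w$ is a quasimode of $T_\nu$, by \eqref{crit}. Conversely, let $w$ be a unit quasimode of $T_\nu$ at $u'$. Then $R_\nu(\chi)w=w+O(h)$, and $T(F)R_\nu(\chi)w=O(\delta h)$ by \eqref{r2} and Lemma \ref{quasi}. For small $h$, both maps are injective on spaces of quasimodes.
\end{proof}

\begin{cor}\label{metric}
Up to $\asymp$, the function $n_T(\xi,\g)$ does not depend on $\g$.
\end{cor}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Consider the cell $(\xi,\max(\hbar,|\pi(\xi)|))$, and fix $r$. If $|\pi(\xi)|\ge\hbar$, the cell is regular. Propositions \ref{cell} and \ref{split}, Lemma \ref{splitcount} and the induction hypothesis then give the required inequality wherever $h\le1/r'$, for some $r'$. At the remaining points $\delta=O(\hbar)$, so quasimodes satisfy $(X_j-\xi_j)v=O(\hbar)$ by \eqref{conc}. By Lemma \ref{quasi}, they are quasimodes for every metric.
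\end{proof}

From now on we write $n_T(\xi)$.

\subsection{Summation over cells}

Let $\Gamma$ be a translate of $c\delta\Z^d$, with $c>0$ fixed. Define $J(g):H\to\ell^2(\Gamma;H)$ by $J(g)v=(\Op_\xi(g)v)_{\xi\in\Gamma}$. Operators on $H$ act diagonally on $\ell^2(\Gamma;H)$.

\begin{lemma}\label{sum}
Let $g$ be real, and write $J=J(g)$.
\begin{enumerate}
\item $J=O(1)$, $\;(T(f)J-JT(f))\e=O(\hbar)$, and $\psi(\Lambda)J-J\psi(\Lambda)=O(h)$.
\item $\diag(\Op_\xi(g'))J\e=J(g'g)\e+O(h)$.
\item If the translates of $g$ by $c\Z^d$ have disjoint supports, then $\e JJ^*\e=\diag(\e\Op_\xi(g)^2\e)+O(h)$.
\item If $\Gamma=c\delta\Z^d$ and the squares of these translates sum to $1$, then $\e J^*J\e=\e+O(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z(\eta)$ be operator valued, with $\|Z(\eta)\|\le a(1+|\eta|)^{-d-1}$. Periodize $Z$ and apply Parseval's identity. This shows that the column
\begin{equation}\label{pars}
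\Big(\int Z(\eta)e^{-i\eta\cdot\xi/\delta}d\eta\Big)_{\xi\in\Gamma}\quad\text{has norm }O(a).
\end{equation}
The same holds for the matrix defined by a kernel $Z(\eta,\eta')$ with this decay in both variables, since its periodization is a bounded kernel on a torus.

Statements 1 and 2 follow from \eqref{pars}, from \eqref{duh}, and from $[\psi(\Lambda),E(\eta)]=O(h|\eta|)$, which is a consequence of \eqref{weight}. For 3, replace $E(\eta)E(\eta')$ by $E(\eta+\eta')$ and remove $\rho$. This changes the matrix by $O(h)$. The new matrix is diagonal, since its entries are Weyl operators of products of translates of $g$.

For 4, put $G=\hat g\,\rho(h\,\cdot)$. Parseval's identity gives
\[
J^*J=(2\pi/c)^d\sum_{n\in(2\pi/c)\Z^d}\int\overline{G(\eta)}\,G(\eta+n)\,E(-\eta)E(\eta+n)\,d\eta.
\]
After compression by $\e$, we may replace $E(-\eta)E(\eta+n)$ by $E(n)$ and $G$ by $\hat g$, at the cost $O(h)$. The coefficient of $E(n)$ is then the $n$-th Fourier coefficient of the constant function $1$.
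\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s5}

We prove a local statement which is suited to induction.

\begin{thm}\label{local}
Let $T,Q$ be local quantizations of $P$, with $n_T(\xi)\preceq n_Q(\xi)$ for $\xi$ in compact sets. For every cutoff $\chi_0\in\cD$, there are $m\in\N$ and $V:H\to H^Q\otimes\C^m$ such that $V=O(1)$ and
\[
Q(f)V-VT(f)=O(\hbar)\quad(f\in\cD),\qquad T(\chi_0)^2\le V^*V+C\hbar^2.
\]
The same holds with $\preceq_\infty$ and $m=\infty$.
\end{thm}

\begin{proof}
We use induction on $d=\dim P$, and treat both versions together. If $P$ is a point, the image under $T$ of its indicator function is within $O(\hbar)$ of a projection. The rank of this projection is $\asymp n_T$, so the claim is clear.

Let $d>0$. Suppose that $V$ intertwines only the functions supported in an open set $U$. Then $VT(\chi)$ intertwines all functions, for any $\chi\in\cD(U)$. Moreover, operators $V$ for finitely many cutoffs can be stacked into a column. By a partition of unity, we may thus assume that $P=U\subset\R^d$.

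Take $\chi_0\prec\chi_1\prec\chi_2$. Choose $K$ and $\delta_*$ in Section \ref{s4} so that $K$ contains the $\delta_*$-neighbourhood of $\supp\chi_2$, and put $Y_j=Q(\kappa x_j)$. It is enough to find an intertwining $V=O(1)$ such that, as $\hbar\to0$,
\begin{equation}\label{goal}
\|VT(\chi_1)v\|\ge\tfrac12\|T(\chi_1)v\|-o(1)\|v\|.
\end{equation}
Indeed, applying this to $T(\chi_0)v$ shows that $6VT(\chi_0)$ has the required properties.

We construct intertwiners on regular cells in Step 1, and decompose $H$ into cells in Step 2. Step 3 deals with the smallest cells, and Step 4 assembles the pieces.

\step{Step 1:} Fix a ball $B_0\Subset B$ about $0$ which lies well inside the part $\D\times U'$ of the Weinstein chart of every regular cell. (For $d=1$ there are no regular cells, and $B_0$ is arbitrary.) Fix $\alpha\prec\beta\prec\theta$ in $\cD(B_0)$ and $c>0$, such that $\theta(0)=1$ and the squares of the translates of $\alpha$ by $c\Z^d$ sum to $1$.

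Apply Proposition \ref{split} to $T_\nu$ and $Q_\nu$, for the family of all regular cells. By Proposition \ref{cell}, Lemma \ref{splitcount} and Corollary \ref{metric}, the resulting local quantizations $T'_\nu,Q'_\nu$ satisfy the hypothesis of the theorem in dimension $d-2$. Let $V'_\nu$ be given by induction, for a cutoff equal to $1$ on the projections of $B_0$ to $U'$. A constant multiple $W_\nu$ of $\Phi_Q^*(1\otimes V'_\nu)\Phi_TT_\nu(\theta)$ then satisfies $W_\nu=O(1)$ and
\[
Q_\nu(g)W_\nu=W_\nu T_\nu(g)+O(h)\quad(g\in\cD(B_0)),\qquad T_\nu(\theta)^2\le W_\nu^*W_\nu+Ch^2.
\]
Put $V_\nu=R^Q_\nu(\theta)W_\nu R_\nu(\beta)^*$. By \eqref{r1}, both $(Y_j-\xi_j)V_\nu$ and $V_\nu(X_j-\xi_j)$ equal $\delta W_\nu T_\nu(u_j\beta)+O(\hbar)$. Also $Q_\nu(\theta)V_\nu=W_\nu T_\nu(\beta)+O(h)$. So, for small $h$ and with $\nu'=\nu$,
\begin{equation}\label{piece}
Y_jV_\nu-V_\nu X_j=O(\hbar),\qquad\|Q_{\nu'}(\theta)V_\nu w\|\ge\|T_\nu(\beta)w\|-\tfrac14\|w\|.
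\end{equation}

\step{Step 2:} Let $L$ be a large constant. From now on the constants in $O(\hbar)$ may depend on $L$, but those in $O(1/L)$ do not. Put $\delta_l=2^lL\hbar$ for $l\ge0$. Take a dyadic partition $\sum_l\varphi_l^2=1$, in which $\varphi_l$ is a smooth function of $\lambda/\delta_l$. For $l\ge1$ this is one fixed function supported in $[1/2,2]$, and for $l=0$ it is supported in $[0,2]$. By \eqref{weight} and by \eqref{pars} in the variable $\log\lambda$, the column $(\varphi_l)_l$ commutes with $T(f)$ up to $O(\hbar)$.

For $\delta_l\le\delta_*$, let $\cN_l$ be the set of cells $(\xi,\delta_l)$ with $\xi\in c\delta_l\Z^d$, which we require to be regular if $l\ge1$. Define
\[
\cJ v=\big(\Op_\nu(\alpha)\varphi_lv\big)_{l,\ \nu\in\cN_l}.
\]
By Lemma \ref{sum}, $\cJ$ is bounded independently of $L$, and
\begin{equation}\label{ana}
X_j\cJ-\cJ X_j=O(\hbar),\qquad\diag(T_\nu(\beta))\cJ=\cJ+O(1/L).
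\end{equation}
We claim that, for $w=T(\chi_1)v$,
\begin{equation}\label{frame}
\|\cJ w\|\ge(1-O(1/L))\|w\|-o(1)\|v\|.
\end{equation}
As $|\pi|\le\delta_*/10$ on $K$, Lemma \ref{calc} shows that the scales $\delta_l>\delta_*$ carry only $O(\hbar)\|v\|$ of $w$. So \eqref{frame} would follow from Lemma \ref{sum}(4) if all lattice points were included in $\cN_l$.

To estimate the omitted points, take $\psi=1$ on $[1/2,2]$ with support in $(2/5,3)$. For $l=0$, take $\psi=1$ on $[0,2]$ with support in $[0,3)$. At scale $\delta_l$, put $Z_\xi=T(\chi_2)\psi(\Lambda)R_\xi(\beta)$. Lemma \ref{sum} gives
\[
J(\alpha)\varphi_lw=\diag(Z_\xi)J(\alpha)\varphi_lw+O(1/L)\|\varphi_lw\|+O(\hbar)\|v\|.
\]
At an omitted point we have $Z_\xi=O(1/L)$. This follows from \eqref{r2} if $\xi\notin K$. If $\xi\in K$ it follows from \eqref{r3}, because $\psi(\Lambda_\xi)=0$ on $B$. There are $O(|\log\hbar|)$ scales, so \eqref{frame} is proved.

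\step{Step 3:} Let $\nu=(\xi,L\hbar)\in\cN_0$. Let $\Pi_\nu$ be the spectral projection of $T_\nu(\beta)$ for $\{|t|\ge1/8\}$. The operator $R_\nu(\beta)$ is bounded below by $1/8$ on $\Pi_\nu H$. For a probe $F$ at $\xi$, formula \eqref{r2} gives $T(F)R_\nu(\beta)=O(L\hbar)$. Hence $\operatorname{rank}\Pi_\nu\le n_T(\xi,r)$ for some $r=r(L)$.

By hypothesis, there is an isometry $\iota_\nu$ of $\Pi_\nu H$ into the sum of $m$ copies of a space of quasimodes of $Q$ at $\xi$. We absorb $\mathbb S$ into the multiplicity and put
\[
V_\nu=\iota_\nu\Pi_\nu R_\nu(\beta)^*.
\]
Both $(Y_j-\xi_j)V_\nu$ and $V_\nu(X_j-\xi_j)$ are $O(\hbar)$, by \eqref{conc} and \eqref{r1}. Moreover,
\[
\|V_\nu w\|\ge\|T_\nu(\beta)w\|-(1/8+O(1/L))\|w\|.
\]
Let $\nu'=(\xi,ML\hbar)$, where $M$ is an integer. If $M$ is large in terms of $L$, then \eqref{conc} makes $Q_{\nu'}(\theta)\iota_\nu-\iota_\nu$ as small as we wish. So \eqref{piece} holds for these cells too. In both Steps 1 and 3, the norm $\|V_\nu\|$ is bounded independently of $L$ and $M$.

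\step{Step 4:} Write $\delta'$ for the scale of $\nu'$, and fix a multiple $c'>2$ of $c$. Divide $\bigcup\cN_l$ into boundedly many classes $\cC$ as follows. We keep $\cN_0$ apart, separate the other scales according to $l$ modulo $8$, and separate the centres according to their cosets modulo $c'\delta'\Z^d$.

Take $\psi=1$ on $[1/8,6]$ with support in $[1/16,8]$. For $\cN_0$, take $\psi=1$ on $[0,6]$ with support in $[0,8]$. Define
\[
\cJ'_\cC w=\big(\Op^Q_{\nu'}(\theta)\,\psi(\lambda^Q/\delta')\,w\big)_{\nu\in\cC}.
\]
As in Step 2, this operator is bounded and commutes with $Y_j$ up to $O(\hbar)$. Different scales in one class have orthogonal spectral cutoffs. By Lemma \ref{sum}(1),(3) and \eqref{r3}, it follows that
\[
\cJ'_\cC(\cJ'_\cC)^*=\diag\big(Q_{\nu'}(\theta)^2\big)+O(1/L).
\]
Now put
\[
Vw=\bigoplus_\cC(\cJ'_\cC)^*\big(V_\nu(\cJ w)_\nu\big)_{\nu\in\cC}.
\]
Then $V=O(1)$ and $Y_jV-VX_j=O(\hbar)$, so that $f(Y)V-Vf(X)=O(\hbar)$. The operator $V$ is unchanged by multiplication by $1_{[0,1/2]}(\lambda)$ on the right and by $1_{[0,1/2]}(\lambda^Q)$ on the left. By \eqref{weyl} and \eqref{outside}, it therefore intertwines $T(f)$ and $Q(f)$ up to $O(\hbar)$. Finally,
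\[
\|Vw\|^2\ge\sum_\nu\|Q_{\nu'}(\theta)V_\nu(\cJ w)_\nu\|^2-O(1/L)\|w\|^2.
\]
By \eqref{piece} and \eqref{ana}, the square root of the sum is at least $\frac34\|\cJ w\|-O(1/L)\|w\|$. Together with \eqref{frame}, this gives \eqref{goal} for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
An isometry as in (a) intertwines the operators $D_\xi$ up to $C\hbar$. Hence $n_T(\xi,r)\le m\,n_Q(\xi,r+C)$.

Conversely, apply Theorem \ref{local} with $\chi_0=1$ near the compact sets of Definition \ref{def} for $T$ and $Q$. Then $V^*V\ge1/2$ for large $k$, and $V^*V$ commutes with every $T(f)$ up to $O(\hbar)$. The isometry $V(V^*V)^{-1/2}$ satisfies (a).
\end{proof}

\section{Supports of quantizations}\label{s6}

\subsection{The support is a complete invariant}

Theorem \ref{local} may be applied with $H^Q=0$. It then says that
\begin{equation}\label{zero}
n_T\preceq0\text{ near }\supp\chi\quad\Longrightarrow\quad T(\chi)=O(\hbar).
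\end{equation}

\begin{lemma}\label{stab}
Let $T$ be a local quantization, with a fixed family of probes.
\begin{enumerate}
\item Given a cutoff $\chi$ and a compact neighbourhood $K$ of its support, there is $r_0$ with the following property. If $\hbar\le1/r_0$ and $\|T(\chi)\|\ge1/2$, then $n_T(\xi,r_0)>0$ for some $\xi\in K$.
\item Given a compact set $K$, there is $r_0$ with the following property. For every $r$ and for small $\hbar$, each $\xi\in K$ with $n_T(\xi,r)>0$ lies within $C(r)\hbar$ of a point $\xi'$ with $n_T(\xi',r_0)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If 1 fails, choose an index violating it for each $r_0\in\N$. The resulting subfamily contradicts \eqref{zero}.

We prove 2 by induction on $d$, the case $d=0$ being clear. Work in a chart, and let $L$ be large in terms of $r$.

Suppose first that $|\pi(\xi)|\le L\hbar$, and take $\nu=(\xi,L\hbar)$. For a cutoff with $\theta(0)=1$, formula \eqref{conc} gives $\|T_\nu(\theta)\|\ge1/2$. Apply 1 to the family of all cells, and then Proposition \ref{cell}. We obtain $\xi'$ within $L\hbar$ of $\xi$, with $r_0$ independent of $r$.

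Otherwise take the regular cell $\nu=(\xi,|\pi(\xi)|)$. Then $T'_\nu$ has a non-zero quasimode at $0$. Apply the induction hypothesis to the family of all regular cells. It gives a point within $C(r)h$ of $0$ which carries a quasimode with constant independent of $r$. Lemma \ref{splitcount} and Proposition \ref{cell} transfer this quasimode back to $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}, parts 1 and 2]
By Lemma \ref{stab}, the sets $\{n_T(\cdot,r)>0\}$ are non-empty and close to each other for large $r$. They lie in a compact set by the last remark of Section \ref{s2}. A bounded cotangent path is a trajectory of a time-dependent Hamiltonian bounded in $\cD$. By Lemma \ref{calc}(3), a quasimode at its initial point gives a quasimode at its endpoint, for some probe. Corollary \ref{metric} and Lemma \ref{stab} now give almost invariance.

Since $D_\xi$ is Lipschitz in $\xi$, the supports of $T$ and $Q$ are close exactly when $n_T\asymp_\infty n_Q$. Stable equivalence clearly implies this relation.

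For the converse we use a standard absorption argument, as in \cite{Vo}. Write $\sim$ for unitary equivalence up to $O(\hbar)$. Theorem \ref{main1} gives $Q^{\oplus\infty}\sim T\oplus R$, where $R$ is the compression of $Q^{\oplus\infty}$ to the complement of the range of $V$. Errors do not accumulate in direct sums. Therefore
\[
Q^{\oplus\infty}\sim T^{\oplus\infty}\oplus R^{\oplus\infty}\sim T^{\oplus\infty}\oplus T^{\oplus\infty}\oplus R^{\oplus\infty}\sim T^{\oplus\infty}\oplus Q^{\oplus\infty}.
\]
By symmetry, the last term is also equivalent to $T^{\oplus\infty}$.
\end{proof}

\subsection{Quantizations with prescribed support}

For a family $S$ of subsets, put $n_S(\xi,r)=1$ if $\dist(\xi,S)\le r\hbar$, and $n_S(\xi,r)=0$ otherwise. We say that a local quantization \emph{has support $S$} if $n_T(\xi)\asymp_\infty n_S(\xi)$ for $\xi$ in compact sets.

\begin{prop}\label{exist}
Let $S$ be an almost invariant family in $P$, and let $P_1\Subset P$ be open. Then $P_1$ has a local quantization with support $S$.
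\end{prop}

\begin{proof}
We use induction on $d$. For a point, take $H=\C$ or $H=0$. In general, we form a direct sum of models on cells, and remove their boundaries by a projection. The projection comes from a scaling element, as in Blackadar and Cuntz \cite{BC}.

\step{Step 1:} Fix a compact neighbourhood $K$ of $\overline{P_1}$. For $\xi\in S\cap K$ with $\delta=|\pi(\xi)|\ge\hbar$, rescale the normal coordinates at $\xi$ by $\delta$, as in Section \ref{s4}. Take a Weinstein chart, and let $S'$ be the projection of $S\cap(\D\times U')$ to $U'$.

Bounded cotangent paths of the rescaled structure are bounded cotangent paths of $\pi$. Hence $\D\times S'$ lies within $O(h)$ of $S$, and $S'$ is almost invariant. By induction, there is a local quantization $T'$ with support $S'$ on a smaller ball. By Lemma \ref{splitcount}, $T_0\otimes T'$ has support $S$.

We thus have a local quantization with Planck constant $h=\hbar/\delta$ and support $S$ on the rescaled ball $B(\xi,\epsilon\delta)$, uniformly in $\xi$. Take $\epsilon$ so small that $|\pi|$ varies by a factor of at most $2$ on the union of two intersecting balls. We also require that each ball meeting $P_1$, and each ball meeting such a ball, lies in $K$.

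\step{Step 2:} Let $L$ be large. Choose a maximal set of centres $\xi_\nu\in S\cap K$ with $\delta_\nu\ge L\hbar$, such that the balls $\frac1{100}B_\nu$ are disjoint. Here $B_\nu=B(\xi_\nu,\epsilon\delta_\nu)$. The balls $\frac1{20}B_\nu$ then cover $S\cap K\cap\{|\pi|\ge L\hbar\}$. Call $\nu$ \emph{terminal} if $\delta_\nu\le2L\hbar$ or $B_\nu\not\subset K$. Add a countable dense subset of $S\cap K\cap\{|\pi|<L\hbar\}$ as further terminal centres.

Let $f\in\cD^+(P_1)$. For terminal $\nu$, put $H_\nu=\C$ and $X_\nu(f)=f(\xi_\nu)$. For the other $\nu$, let $T_\nu$ on $H_\nu$ be the model of Step 1. Take cutoffs $\alpha\prec\beta\prec\kappa$, fixed in the rescaled chart and supported in $\frac12B_\nu$, with $\alpha=1$ on $\frac14B_\nu$. Put
\[
X_\nu(f)=f(\xi_\nu)+T_\nu\big(\kappa(f-f(\xi_\nu))\big).
\]
On $\bigoplus H_\nu\otimes\ell^2$, define
\[
X=\bigoplus X_\nu,\qquad A=\bigoplus T_\nu(\alpha),\qquad\Delta=\bigoplus\delta_\nu(1-T_\nu(\beta)),
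\]
with $A=1$ and $\Delta=0$ on the terminal blocks. The functions $(f-f(\xi_\nu))/\delta_\nu$ are bounded in the rescaled charts, and $\kappa=1$ near $\supp\beta$. Hence
\begin{equation}\label{open}
\begin{split}
X(f)X(g)-X(fg)&=\Delta\,O(1)+O(\hbar),\\
[X(f),X(g)]-i\hbar X(\{f,g\})&=\hbar\Delta\,O(1)+O(\hbar^2).
\end{split}
\end{equation}
On a terminal block this holds because either $|\pi(\xi_\nu)|\le2L\hbar$ or $\xi_\nu\notin P_1$.

\step{Step 3:} We construct an operator $Z$ which moves every block into the region where $A=1$. For non-terminal $\nu$, write $\alpha=\sum_a\alpha_a$. This is a fixed finite sum, in which $\alpha_a$ is supported in $\supp\alpha$ and in a ball $O_a$ of radius $\epsilon\delta_\nu/100$. If $O_a$ misses $S$, then $T_\nu(\alpha_a)=O(h_\nu)$ by \eqref{zero}, and we put $Z_{\nu a}=0$. Otherwise $O_a\subset\frac14B_\mu$ for some $\mu$, and there are two cases.

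If $\mu$ is not terminal, then $T_\nu$ and $T_\mu$ have comparable scales and the same support on $O_a$. Take $\alpha_a\prec\alpha'_a\in\cD(O_a)$. Let $V$ be given by Theorem \ref{local} with $m=\infty$ and $\chi_0=\alpha_a'$, and put $Z_{\nu a}=T_\mu(\alpha'_a)VT_\nu(\alpha_a)$.

If $\mu$ is terminal, put $Z_{\nu a}=VT_\nu(\alpha_a)$, where $V$ is any isometry into the block $\mu$. In this case either $\delta_\nu\le4L\hbar$, or both balls miss $P_1$.

In both cases $Z_{\nu a}$ intertwines $X_\nu$ and $X_\mu$ up to $O(\hbar)$. For terminal $\nu$, we use a single piece, namely the identity of its block. Now use the factors $\ell^2$ to give all pieces mutually orthogonal ranges, and let $Z$ be their sum. Let $Z'$ be a second copy, with range orthogonal to that of $Z$. Then $[Z,X(f)]=O(\hbar)$ and $Z\Delta=O(\hbar)$. With constants independent of $L$,
\[
Z=O(1),\qquad(1-A)Z=O(1/L),\qquad\|Aw\|\le C\|Zw\|+O(1/L)\|w\|.
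\]
The same estimates hold for $Z'$.

For large $L$, the operator $W=Z+1-A$ is therefore bounded below, independently of $L$. It commutes with $X(f)$ up to $O(\hbar)$, and so does the projection
\[
\Pi=1-W(W^*W)^{-1}W^*.
\]
Since $W\Delta=\Delta+O(\hbar)$ and $\Pi W=0$, we have $\Pi\Delta=O(\hbar)$. By \eqref{open} and \eqref{compress}, the compression $T=\Pi X\Pi$ is a local quantization of $P_1$.

\step{Step 4:} It remains to compute the support. Let $\xi\in S$ lie in a compact subset of $P_1$, and let $F$ be a probe at $\xi$. If $\xi$ is within $O(\hbar)$ of a terminal centre, let $w$ be a unit vector of that block. Otherwise $\xi\in\frac1{20}B_\nu$ with $\nu$ non-terminal, and we let $w$ be a unit quasimode of $T_\nu$ at $\xi$. In both cases $X(F)w=O(\hbar)$ and $Aw=w+O(1/L)$. As $W^*Z'=O(1/L)$, we have $\Pi Z'=Z'+O(1/L)$. So $\Pi Z'w$ has norm bounded below, and it is a quasimode of $T$ at $\xi$. It is then also a quasimode at all points within $O(\hbar)$ of $\xi$.

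Conversely, let $w=\Pi w$ be a unit quasimode of $T$ at a point $\xi$. Then $X(F)w$ and $\Delta w$ are $O(\hbar)$, and the same holds for some normalized block component $w_\nu$. For terminal $\nu$, this gives $\dist(\xi,\xi_\nu)=O(\hbar)$. For non-terminal $\nu$, it gives $\dist(\xi,\xi_\nu)=O(\delta_\nu)$, which suffices unless $h_\nu$ is small.

In the remaining case $F/\delta_\nu$ is bounded in the rescaled chart, and
\[
T_\nu(\beta)w_\nu=w_\nu+O(h_\nu),\qquad T_\nu(\kappa F/\delta_\nu)w_\nu=O(h_\nu).
\]
This is impossible if $F/\delta_\nu$ is uniformly invertible near $\supp\beta$. So $\xi$ lies near $\supp\beta$, and $w_\nu$ is a quasimode of $T_\nu$ at $\xi$. Since $T_\nu$ has support $S$, we conclude that $\dist(\xi,S)=O(\delta_\nu h_\nu)=O(\hbar)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}, part 3]
Let the sets $S_k$ lie in a compact set $K_0$. Apply Proposition \ref{exist} with $P_1\supset K_0$, and take $\theta\in\cD(P_1)$ equal to $1$ near $K_0$. By \eqref{zero}, $T$ is $O(\hbar)$ on test functions supported away from $K_0$. In particular, $T(\theta)$ is within $O(\hbar)$ of a projection $\Pi$. Fix a point $\xi_0$. By \eqref{compress}, the map
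\[
f\longmapsto f(\xi_0)+\Pi T\big(\theta(f-f(\xi_0))\big)\Pi
\]
is a quantization of $P$ on $\Pi H$. It agrees with $T$ on $\cD(P_1)$ up to $O(\hbar)$, so its support is $S$ by \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
The constant sequence $P$ is almost invariant. So it suffices to show that $\varrho=\max\dist(\cdot,S_k)$ is $O(\hbar)$ for every almost invariant sequence of non-empty sets. In the symplectic case this holds because any two points are joined by a bounded cotangent path.

In the second case, the leaves are the right orbits of the connected upper triangular group $G$. Each orbit is dense \cite{He}. By compactness, for every $\epsilon>0$ there is a compact subset of $G$ all of whose orbits are $\epsilon$-dense. Hence $\varrho\to0$.

Fix a diagonal $a\in G$ such that $n\mapsto a^{-1}na$ strongly contracts the lower unipotent group. Given $y\in P$, choose $s\in S_k$ within $2\varrho$ of $ya^{-1}$. Write $s=ya^{-1}ng$, with $n$ lower unipotent of size $O(\varrho)$ and $g\in G$ bounded. The point $sg^{-1}a=y(a^{-1}na)$ lies within $\varrho/2$ of $y$, and within $O(\hbar)$ of $S_k$. Thus $\varrho\le\varrho/2+O(\hbar)$.
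\end{proof}

\end{document}
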